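\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,parskip}
\setlist[enumerate]{label=(\roman*)}
\newtheorem{theoA}{Theorem}
\renewcommand{\thetheoA}{\Alph{theoA}}
\newtheorem{corA}[theoA]{Corollary}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{ex}[theo]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\inv}{inv}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Kb}{\overline K}
\newcommand{\cH}{\mathcal H}

\title{\bf Brauer pairs and a mass formula\\ for local Galois representations}
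\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We propose a formula for the number of homomorphisms from the absolute Galois group of an $\ell$-adic field to a finite group $G$, in terms of the $\ell$-defects and local Schur invariants of the characters of $G$. We prove it for solvable groups, which determines the number of Galois extensions of any $\ell$-adic field with any given group. We also prove it for general linear groups in defining characteristic, which counts the mod $\ell$ Galois representations of any dimension. For an arbitrary finite group we show that the homomorphisms are counted, block by block, by Robinson's alternating sum over the complex of Brauer pairs. As a consequence, Dade's Projective Conjecture is equivalent to the blockwise form of the formula.
\end{abstract}

\section*{Introduction}

Let $B$ be an $\ell$-block of a finite group $G$. The conjectures of Dade \cite{Dad} and Robinson \cite{Rob} express the number $k^d(B)$ of irreducible characters of defect $d$ in $B$ as an alternating sum over chains of $B$-Brauer pairs. With these conjectures in view, Rossi determined the homotopy type of the complex of Brauer pairs of a finite reductive group \cite{Ros1,Ros2}. Two of their best known consequences have since been established: the McKay Conjecture by Cabanes and Sp\"ath \cite{CS}, and the blockwise Alperin Weight Conjecture in the preprint \cite{OAI}. Dade's Conjecture itself is open, and it has not been clear what the alternating sums count. In this paper we show that they count local Galois representations.

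Let $K$ be an extension of $\Q_\ell$ of finite degree $n$, with absolute Galois group $\Gamma_K$. We view characters as taking values in $\Kb$ and write $\Irr_K(G)$ for the set of irreducible characters with values in $K$. Each $\chi\in\Irr_K(G)$ determines a simple component of $KG$ with centre $K$, and hence a Hasse invariant $\inv_K(\chi)\in\Q/\Z$. Set $e_K(\chi)=\exp(2\pi i\inv_K(\chi))$, and let $d(\chi)$ be the $\ell$-defect of $\chi$. The subject of this paper is the \emph{mass formula}
\begin{equation}\label{MF}
\frac{|\Hom(\Gamma_K,G)|}{|G|}=\sum_{\chi\in\Irr_K(G)}e_K(\chi)\,\ell^{\,n\,d(\chi)},\tag{MF}
\end{equation}
which we conjecture to hold for all $G$ and $K$.

Notice that $\ell^{nd(\chi)}$ is the normalised absolute value of $\chi(1)/|G|$ in $K$. Read in this way, \eqref{MF} becomes $|G|=\sum\chi(1)^2$ for $K=\mathbb C$ and the Frobenius--Schur count of involutions for $K=\mathbb R$. It is also an arithmetic counterpart of the Frobenius--Mednykh formula for surface groups. For $G=Q_8$ and $K=\Q_2$ it reads $224/8=4\cdot 8-4$.

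\begin{theoA}\label{thmA}
The mass formula holds for every finite solvable group $G$, every prime $\ell$ and every finite extension $K$ of $\Q_\ell$.
\end{theoA}

Galois groups of $\ell$-adic fields are solvable. M\"obius inversion in the subgroup lattice therefore solves their enumeration problem.

\begin{corA}\label{corB}
For a finite solvable group $G$, the number of Galois extensions of $K$ in $\Kb$ with group isomorphic to $G$ is
\[\frac1{|\Aut(G)|}\sum_{H\le G}\mu(H,G)\,|H|\sum_{\chi\in\Irr_K(H)}e_K(\chi)\,\ell^{\,n\,d(\chi)}.\]
\end{corA}

For $\ell$-groups this number was found by Shafarevich \cite{Sha}, when $K$ has no root of unity of order $\ell$, and by Yamagishi \cite{Yam} in general. Yamagishi's character formula, obtained from the Demushkin relation, is the closest precedent known to us. Krasner \cite{Kra} counted all extensions of a given degree, and we shall see that his result is \eqref{MF} for symmetric groups. Our proof uses no presentation of $\Gamma_K$ and includes $\ell=2$.

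We now turn to arbitrary finite groups. Call $K$ \emph{large for $G$} if it contains a primitive $|G|$-th root of unity. In this case we use Brauer pairs to split the left-hand side of \eqref{MF} into contributions $M_K(B)$ of the $\ell$-blocks of $G$ (Definition \ref{def:block}). Let $w^d(B)$ be Robinson's alternating sum, recalled in \eqref{eq:w}. His Ordinary Weight Conjecture asserts that $k^d(B)=w^d(B)$ for all $d$.

\begin{theoA}\label{thmC}
Let $B$ be an $\ell$-block of a finite group $G$ and let $K$ be large for $G$. Then
\[M_K(B)=\sum_{d\ge0}w^d(B)\,\ell^{\,nd}.\]
In particular, the Ordinary Weight Conjecture holds for $B$ if and only if
\begin{equation}\label{BMF}
M_K(B)=\sum_{\chi\in\Irr(B)}\ell^{\,n\,d(\chi)}\tag{BMF}
\end{equation}
for all large $K$. Dade's Projective Conjecture holds for all finite groups at the prime $\ell$ if and only if \eqref{BMF} holds for all $\ell$-blocks of all finite groups and all large $K$.
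\end{theoA}

The first two assertions use \cite{OAI}, while the last one does not. After summing over the blocks, the theorem of Cabanes and Sp\"ath says that the two sides of \eqref{MF} have the same leading term as polynomials in $\ell^n$.

This connection also lets us carry results from block theory to arithmetic. Starting from the theorem of Olsson and Uno \cite{OU} we obtain the following count.

\begin{theoA}\label{thmD}
Let $q$ be a power of $\ell$, and let $q_0$ be the order of the intersection of $\F_q$ with the residue field of $K$. The mass formula holds for $\GL_m(q)$ over every $K$. Explicitly,
\[\frac{|\Hom(\Gamma_K,\GL_m(q))|}{|\GL_m(q)|}=\sum_\lambda q^{\,n\left(\binom m2-a(\lambda)\right)},\qquad a(\lambda)=\sum_{x}\sum_{i\ge1}(i-1)\lambda(x)_i,\]
where $\lambda$ runs over the partition-valued functions on $\overline\F_\ell^\times$ of total size $m$ with $\lambda(x^{q_0})=\lambda(x)$.
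\end{theoA}

The left-hand side is the number of $\F_q$-points, weighted by automorphisms, of the Emerton--Gee stack of rank $m$ \cite{EG}. For $m=2$ it equals $q^nq_0(q_0-1)+q_0-1$.

Theorem \ref{thmA} is proved for twisted forms of finite groups, which we call gerbes. In that generality the formula reduces to simple groups.

\begin{theoA}\label{thmE}
Suppose that the mass formula holds for all gerbes over $\ell$-adic fields whose band is a non-abelian simple section of $G$. Then \eqref{MF} holds for $G$ over every $K$. Moreover, for every $K$ and every $d>0$,
\begin{equation}\label{signed}
\sum_{\sigma}(-1)^{|\sigma|}\sum_{\chi\in\Irr_K(G_\sigma),\ d(\chi)=d}e_K(\chi)=0,\tag{$*$}
\end{equation}
where $\sigma$ runs over the $G$-classes of chains $1=Q_0<\dots<Q_{|\sigma|}$ of $\ell$-subgroups.
\end{theoA}

For large $K$, the identity \eqref{signed} is Dade's Conjecture summed over all blocks. For general $K$ it involves the Galois automorphisms of Navarro \cite{Nav} and the local invariants of Turull \cite{Tur}, who proved his refinement for $\ell$-solvable groups by other methods. The reduction theorems of Sp\"ath \cite{Spa} and Rossi \cite{Ros3} are blockwise and ask for bijections of character triples. Theorem \ref{thmE} ignores blocks, but its hypothesis is numerical and it keeps track of fields of values. We stress that neither Dade's Conjecture nor \eqref{MF} is proved here for all finite groups.

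In Section \ref{sec:pre} we introduce gerbes and develop their Clifford theory. Section \ref{sec:solv} contains the proof of Theorem \ref{thmA} and the reduction to simple groups. In Section \ref{sec:pairs} we bring in Brauer pairs and prove Theorems \ref{thmC} and \ref{thmE}. Section \ref{sec:def} proves Theorem \ref{thmD} and ends by recovering Krasner's formula.

\section{Preliminary results on gerbes}\label{sec:pre}

Write $\Gamma=\Gamma_K$ and $e_K=\exp(2\pi i\inv_K)\colon\Br(K)\to\mathbb C^\times$. All maps between profinite groups are continuous, and cohomology is written additively. We use the following results of local class field theory \cite[Chapter VII]{NSW}. For a finite $\Gamma$-module $A$ with dual $A^\vee=\Hom(A,\Kb^\times)$, the cup product $H^i(K,A)\times H^{2-i}(K,A^\vee)\to\Br(K)$ is perfect, and
\begin{equation}\label{eq:euler}
|H^1(K,A)|=|H^0(K,A)|\,|H^2(K,A)|\,|A|_\ell^{\,n}.
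\end{equation}
Corestriction preserves Hasse invariants, and $H^3(K,\Kb^\times)=0$.

\begin{defin}
A \emph{gerbe} over $K$ is a pair $(E,\alpha)$ consisting of a surjection of profinite groups $\pi\colon E\to\Gamma$ with finite kernel $G$, called the \emph{band}, and a class $\alpha\in H^2(E,\Kb^\times)$. Here $E$ acts on $\Kb$ through $\pi$.
\end{defin}

Let $\widetilde E$ be the extension of $E$ by $\Kb^\times$ with class $\alpha$, and let $\widetilde X$ denote the preimage of a closed subgroup $X\le E$. An \emph{$\alpha$-module} of $X$ is a finite-dimensional $\Kb$-space with a continuous semilinear action of $\widetilde X$ in which $\Kb^\times$ acts by scalar multiplication. For $N\le G$ normal in $E$, the simple $\alpha$-modules of $N$ form an $E$-set $\Irr_\alpha(N)$. The defect of $\theta\in\Irr_\alpha(N)$ is given by $\ell^{d(\theta)}=(|N|/\dim\theta)_\ell$.

Let $V$ afford $\theta$. Consider the pairs $(x,f)$, where $x\in\widetilde E_\theta$ and $f$ is a $\pi(x)$-semilinear bijection of $V$ with $f(yv)=(xyx^{-1})f(v)$ for all $y\in\widetilde N$. They form a group in which $\widetilde N$ embeds diagonally. The quotient by $\widetilde N$ is an extension of $E_\theta/N$ by $\Kb^\times$, embedded through the first coordinate. We denote its class by $\alpha_\theta\in H^2(E_\theta/N,\Kb^\times)$. It is the obstruction to extending $V$, in the sense that $V$ extends to an $(\alpha-\alpha_\theta)$-module of $E_\theta$, and its formation commutes with restriction to subgroups containing $N$. If $N=G$ and $\theta$ is $E$-invariant, then $\alpha_\theta\in\Br(K)$. We set
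\[M(E,\alpha)=\frac1{|G|}\sum_{\rho}e_K(\rho^*\alpha),\qquad Z(E,\alpha)=\sum_{\chi\in\Irr_\alpha(G)^E}e_K(\alpha_\chi)\,\ell^{\,nd(\chi)},\]
where $\rho$ runs over the finitely many homomorphic sections of $\pi$. We say that the \emph{mass formula holds} for $(E,\alpha)$ if these two numbers agree.

For $(G\times\Gamma,0)$ we write $M_K(G)$ and $Z_K(G)$. These are the two sides of \eqref{MF}. Indeed $\alpha_\chi$ is then the class of the simple component of $KG$, up to a sign which is the same for all $\chi$. This sign does not affect the sum, because passing to the dual character inverts the class.

Three properties follow at once from the definitions. Both $M$ and $Z$ are multiplicative on fibre products $(E_1\times_\Gamma E_2,\alpha_1+\alpha_2)$. Both are replaced by their complex conjugates when $\alpha$ is replaced by $-\alpha$. Both are multiplied by $e_K(\beta)$ when a class $\beta\in\Br(K)$ is added to $\alpha$.

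\begin{lem}\label{lem:cliff}
Let $N\le G$ be normal in $E$, and let $\Theta$ be a set of representatives for the $E$-stable $G$-orbits on $\Irr_\alpha(N)$. Then
\[Z(E,\alpha)=\sum_{\theta\in\Theta}\ell^{\,nd(\theta)}Z(E_\theta/N,\alpha_\theta).\]
If the mass formula holds for all gerbes $(E',\alpha|_{E'})$ with $E'\le E$ and band $N$, then the same identity holds with $M$ in place of $Z$.
\end{lem}

\begin{proof}
As in ordinary Clifford theory, $\psi\mapsto\chi=\Ind_{G_\theta}^G(V\otimes\psi)$ is a bijection from $\Irr_{\alpha_\theta}(G_\theta/N)$ onto the set of elements of $\Irr_\alpha(G)$ lying over $\theta$. We have $d(\chi)=d(\theta)+d(\psi)$. Moreover $\chi$ is $E$-invariant exactly when $E=GE_\theta$ and $\psi$ is $E_\theta$-invariant. In that case, extend $\psi$ to an $(\alpha_\theta-\beta)$-module of $E_\theta/N$, where $\beta=(\alpha_\theta)_\psi$. Tensoring with $V$ and inducing to $E$ gives an $(\alpha-\beta)$-module extending $\chi$. Hence $\alpha_\chi=\beta$, and the first identity follows.

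Next, the sections of $E$ lifting a section $\bar\rho$ of $E/N$ are the sections of the preimage $E_{\bar\rho}$ of $\bar\rho(\Gamma)$, which is a gerbe with band $N$. By hypothesis,
\[M(E,\alpha)=\frac1{|G:N|}\sum_{\bar\rho}Z(E_{\bar\rho},\alpha)=\frac1{|G:N|}\sum_{\theta}\ell^{\,nd(\theta)}\sum_{\bar\rho(\Gamma)\le E_\theta/N}e_K(\bar\rho^*\alpha_\theta).\]
The inner sum is empty unless $E=GE_\theta$, in which case it equals $|G_\theta:N|\,M(E_\theta/N,\alpha_\theta)$. Collecting the $\theta$ into $G$-orbits completes the proof.
\end{proof}

\begin{lem}\label{lem:ab}
The mass formula holds if the band $A$ has abelian preimage $\widetilde A$.
\end{lem}

\begin{proof}
Here $\Irr_\alpha(A)$ is the set of splittings $\widetilde A\to\Kb^\times$. It is a torsor under $A^\vee$, with class $\eta\in H^1(K,A^\vee)$, and its invariant elements form a torsor under $H^0(K,A^\vee)$ if $\eta=0$. If $\eta\neq0$ there are no invariant elements. Let $\varepsilon\in H^2(K,A)$ be the class of the extension $E$. For invariant $\theta$ and $\lambda\in H^0(K,A^\vee)$ we have $\alpha_{\theta\lambda}=\alpha_\theta\pm\lambda\cup\varepsilon$. Thus if $\varepsilon\ne0$, then $Z=0$ by duality, and $M=0$ because there are no sections.

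Suppose that a section $\rho$ exists. The others are the $z\rho$ with $z\in Z^1(\Gamma,A)$. The difference $(z\rho)^*\alpha-\rho^*\alpha$ is the image of $z$ under the connecting map of $\widetilde A$, namely $\pm z\cup\eta$. If $\eta\neq0$, then $M=0$ by duality, and $Z=0$. If $\eta=0$, then $\alpha_\theta=\rho^*\alpha$ for every invariant $\theta$, so that
\[M=e_K(\rho^*\alpha)\frac{|H^1(K,A)|}{|H^0(K,A)|},\qquad Z=e_K(\rho^*\alpha)\,|H^0(K,A^\vee)|\,|A|_\ell^{\,n}.\]
These agree by duality and \eqref{eq:euler}.
\end{proof}

Finally, let $(E',\alpha')$ be a gerbe with band $G'$ over an extension $L$ of $K$ of degree $m$. Embed $\Gamma$ in $\Gamma_L\wr S_m$ by means of coset representatives, and let $E$ be its preimage in $E'\wr S_m$. Let $E_1\le E$ be the preimage of $\Gamma_L$, and let $p\colon E_1\to E'$ be the first coordinate. The \emph{Weil restriction} of $(E',\alpha')$ is the gerbe $(E,\alpha)$ with $\alpha=\cor_{E_1}^E(p^*\alpha')$. Its band is $(G')^m$, on which $\alpha$ is the external sum of the conjugates of $\alpha'|_{G'}$.

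\begin{lem}\label{lem:weil}
Weil restriction preserves both $M$ and $Z$.
\end{lem}

\begin{proof}
By Shapiro's lemma, $\rho\mapsto\rho'=p\circ\rho|_{\Gamma_L}$ is a bijection on conjugacy classes of sections and preserves their centralisers in the band. Since $E=\rho(\Gamma)E_1$, the double coset formula gives $\rho^*\alpha=\cor(\rho'^*\alpha')$. This proves the claim for $M$.

The invariant elements of $\Irr_\alpha(G)$ are the tensor products $\chi$ of the conjugates of an invariant $\chi'\in\Irr_{\alpha'}(G')$. Tensor induction of an extension of $\chi'$ shows that $\alpha_\chi=\cor(\alpha'_{\chi'})$. Since $n\,d(\chi)=[L:\Q_\ell]\,d(\chi')$, the claim for $Z$ follows.
\end{proof}

\section{The solvable case}\label{sec:solv}

Call a gerbe \emph{fully ramified} if its band $A$ is an elementary abelian $r$-group, for some prime $r$, and the commutator pairing $A\times A\to\mu_r$ of $\widetilde A$ is non-degenerate. Then $A$ is a \emph{symplectic module}, that is, a $\Gamma$-module with an equivariant non-degenerate alternating pairing into $\mu_r$. The set $\Irr_\alpha(A)$ consists of a single module $V$, of dimension $|A|^{1/2}$. Hence $Z\ne0$, and we may define $\gamma=M/Z$. Every symplectic module occurs: take for $\widetilde E$ the group of semilinear maps of $V$ that normalise $\widetilde A$ and act on $A$ as the corresponding element of $\Gamma$. The main step towards Theorem \ref{thmA} is to prove that $\gamma=1$.

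\begin{lem}\label{lem:witt}
The number $\gamma=\gamma_K(A)$ depends only on the symplectic module $A$. Furthermore:
\begin{enumerate}
\item $\gamma_K(A)=\gamma_K(I^\perp/I)$ for every totally isotropic submodule $I$;
\item $\gamma_K(A\perp A')=\gamma_K(A)\gamma_K(A')$;
\item $\gamma_K(\Ind_{\Gamma_L}^{\Gamma}A')=\gamma_L(A')$ for every finite extension $L/K$.
\end{enumerate}
In particular, $\gamma_K(A)$ is a product of values of $\gamma_K$ on irreducible subquotients of $A$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:ab} we may apply Lemma \ref{lem:cliff} with $N=I$. The group $A$ is transitive on $\Irr_\alpha(I)$ with stabiliser $I^\perp$. So $\gamma$ is unchanged on passing to $(E_\theta/I,\alpha_\theta)$, which is fully ramified with module $I^\perp/I$.

If two gerbes have the same module $A$, the diagonal of $A\times A$ is a maximal totally isotropic submodule for $(E_1\times_\Gamma E_2,\alpha_1-\alpha_2)$. Hence $\gamma_1\overline{\gamma_2}=1$. The same holds for two copies of the second gerbe, so $\gamma_1=\gamma_2$. This proves the first claim and (i). Part (ii) is multiplicativity, and (iii) is Lemma \ref{lem:weil}. Finally, a module without non-zero totally isotropic submodules is an orthogonal sum of irreducible ones.
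\end{proof}

To compute $\gamma$ we use a \emph{theta group}. This is a finite $\Gamma$-group $\cH$ which is a central extension of $A$ by a group of roots of unity, with the given commutator pairing. It defines a fully ramified gerbe with $\widetilde E=(\cH\Kb^\times)\rtimes\Gamma$. Write $\beta\in\Br(K)$ for the obstruction attached to $V$, and $\delta\colon H^1(K,A)\to\Br(K)$ for the connecting map of $\cH$. Both make sense over any field of characteristic zero and commute with field extensions. Taking determinants shows that $\beta$ is killed by the dimension of any subspace of $V$ preserved by the semilinear maps that implement $\Gamma$.

By a result of Zarhin (see \cite[Section 2]{PR}), $\delta(z+z')-\delta(z)-\delta(z')=\pm z\cup z'$. Since $A\cong A^\vee$, equation \eqref{eq:euler} gives
\begin{equation}\label{eq:gauss}
\gamma_K(A)=e_K(-\beta)\,|H^1(K,A)|^{-1/2}\sum_{z\in H^1(K,A)}e_K(\delta(z)).
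\end{equation}
If $\delta$ vanishes on a subgroup $Y$ with $Y=Y^\perp$, then averaging over the cosets of $Y$ shows that the sum in \eqref{eq:gauss} is $|Y|=|H^1(K,A)|^{1/2}$.

\begin{prop}\label{prop:odd}
If $r$ is odd, then $\gamma_K(A)=1$.
\end{prop}

\begin{proof}
We may assume that $A$ is irreducible. Take $\cH=A\times\mu_r$, with multiplication twisted by the square root of the pairing. Then $\delta(z)=\pm\frac12z\cup z$. The automorphism $(a,\zeta)\mapsto(-a,\zeta)$ commutes with $\Gamma$, and it is implemented on $V$ by a unique involution of trace $1$. The eigenspaces of this involution have the coprime dimensions $(\dim V\pm1)/2$, so $\beta=0$. It remains to find a subgroup $Y=Y^\perp$ of $H^1(K,A)$. If $r\ne\ell$, then $H^1(K,A)=0$ by \eqref{eq:euler}, because $A^\Gamma=0$. So let $r=\ell$.

Let $L$ be the field cut out by $A$ and let $\Delta=\mathrm{Gal}(L/K)$. Notice that $\mu_\ell\subseteq L$. As $A$ is faithful and irreducible, $\Delta$ has no non-trivial normal $\ell$-subgroup. Thus its inertia subgroup $I$ is a cyclic $\ell'$-group, $\Delta/I$ is cyclic, and a Sylow $\ell$-subgroup $R$ of $\Delta$ acts faithfully on $I$. The characters of $I$ occurring in $A$ are faithful, so $R$ permutes them freely. Hence $A$ is a projective $\F_\ell\Delta$-module, and restriction identifies $H^1(K,A)$ with $H^1(L,A)^\Delta$.

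Set $c=\ell\, v_L(\ell)/(\ell-1)$, an integer divisible by $\ell$, and let $U^i$ be the image of $1+\mathfrak m_L^i$ in $L^\times/L^{\times\ell}$. For $0<i<c$, the orthogonal complement of $U^i$ under the Hilbert symbol is $U^{c-i+1}$, and $U^i=U^{i+1}$ if $\ell$ divides $i$ (see \cite{Dal}). If $c$ is even, then $\ell$ divides $c/2$. Therefore $U^j$ is its own orthogonal complement for $j=\lfloor c/2\rfloor+1$, whatever the parity of $c$. Now
\[Y_L=U^j\otimes A(-1)\ \subseteq\ (L^\times/L^{\times\ell})\otimes A(-1)=H^1(L,A)\]
is $\Delta$-stable and projective, and $Y_L=Y_L^\perp$. By projectivity $Y=\cor(Y_L)$ is identified with $Y_L^\Delta$. A class in $H^1(K,A)$ is orthogonal to $\cor(Y_L)$ exactly when its restriction is orthogonal to $Y_L$. Hence $Y=Y^\perp$.
\end{proof}

For $r=2$ we use a global argument, modelled on Deligne's treatment of local constants \cite{Del}.

\begin{prop}\label{prop:two}
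If $r=2$, then $\gamma_K(A)=1$.
\end{prop}

\begin{proof}
The diagonal of $A\perp A$ is totally isotropic, so $\gamma_K(A)=\pm1$. An irreducible module over $\F_2$ has at most one symplectic structure up to isometry. Indeed, in its endomorphism field every element fixed by the adjoint involution has the form $xx^*$. By Lemma \ref{lem:witt} it follows that
\[\gamma_K(A)=\prod_X\gamma_K(X)^{[A:X]},\]
where $X$ runs over the irreducible symplectic modules and $[A:X]$ is the composition multiplicity. In particular $\gamma_K(A)=1$ if $\Gamma$ acts through a $2$-group.

Let $H$ be the image of $\Gamma$ in $\GL(A)$. By Solomon's induction theorem, an odd multiple of $1_H$ is an integral combination of permutation characters $\Ind_{H_i}^H1$, where each $H_i$ is a semidirect product of a normal cyclic group of odd order and a $2$-group. Multiply this relation by the class of $A$ and apply Lemma \ref{lem:witt}. We are reduced to the case where $A$ is irreducible and $H=C\rtimes S$, with $C\neq1$ cyclic of odd order and $S$ a $2$-group. Then $A^C=0$.

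Let $\cH$ be the central product of $\mu_4$ with an extraspecial group of order $2|A|$. Its automorphism group is an extension of $\mathrm{Sp}(A)\times\Aut(\mu_4)$ by $A$. Since $A^C=0$, we have $H^2(H\times\Aut(\mu_4),A)=0$, and so $H\times\Aut(\mu_4)$ acts on $\cH$. Over any field of characteristic zero, a homomorphism from the absolute Galois group to $H$, together with the cyclotomic character, now makes $\cH$ a theta group.

By Krasner's lemma there are a totally imaginary number field $F$, a place $v_0$ with $F_{v_0}=K$, and a homomorphism $\Gamma_F\to S$ extending the given one on $\Gamma$. Let $\Sigma_0$ consist of $v_0$, the places above $2$, and the places where this homomorphism ramifies. The map
\[H^1(F,C)\to\prod_{v\in\Sigma_0}H^1(F_v,C)\]
is surjective. Indeed, $C$ is a direct summand of the module induced from its restriction to the $S$-extension of $F$, and over that field the Grunwald--Wang theorem applies since $|C|$ is odd. Hence we can lift to a homomorphism $\Gamma_F\to H$ which is the given one at $v_0$ and has image conjugate into $S$ at the other places of $\Sigma_0$. Write $\gamma_v=\gamma_{F_v}(A)$. Then $\gamma_v=1$ for $v\in\Sigma_0\setminus\{v_0\}$.

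Let $v\notin\Sigma_0$ be a finite place. Its inertia group $I$ acts on $\cH$ through $C$. So $\cH$ becomes unramified over an extension of $F_v$ of odd degree, namely the one fixed by a Sylow $2$-subgroup of the local image. Over that extension $\delta$ vanishes on unramified classes, since $H^2(\widehat\Z,\mu_4)=0$. Also $\beta$ vanishes there: up to sign it is the class of the descended twisted group algebra of $A$, which has an Azumaya order because $|A|$ is a unit. As $\beta$ and the values of $\delta$ have $2$-power order, both statements hold already over $F_v$. Furthermore $A=A^I\perp[A,I]$, and $H^1(F_v,[A,I])=0$ by \eqref{eq:euler}. So the unramified classes form their own orthogonal complement, and \eqref{eq:gauss} gives $\gamma_v=1$.

Finally, let $\Sigma\supseteq\Sigma_0$ be a finite set of finite places outside which $\cH$ is unramified. By Poitou--Tate duality \cite[Chapter VIII]{NSW}, the global classes unramified outside $\Sigma$ have image $Y=Y^\perp$ in $\bigoplus_{v\in\Sigma}H^1(F_v,A)$. The reciprocity law for $\Br(F)$ shows that $\sum_{v\in\Sigma}\inv_v\delta$ vanishes on $Y$, and that $\sum_{v\in\Sigma}\inv_v\beta=0$. Multiplying the formulas \eqref{eq:gauss} gives $\prod_{v\in\Sigma}\gamma_v=1$. Thus $\gamma_{v_0}=1$.
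\end{proof}

The next result contains Theorem \ref{thmA}, and hence Corollary \ref{corB}, as well as the first assertion of Theorem \ref{thmE}.

\begin{theo}\label{thm:red}
Let $G$ be a finite group. Assume the mass formula for all gerbes over $\ell$-adic fields whose band is a non-abelian simple section of $G$. Then it holds for all gerbes with band $G$. In particular, it holds for every gerbe with solvable band.
\end{theo}

\begin{proof}
We argue by induction on $|G|$, the case $G=1$ being clear. By Lemma \ref{lem:cliff} we may assume that $G$ is a minimal normal subgroup of $E$. If $G$ is abelian, the radical of the commutator pairing is $G$ or $1$. Then Lemma \ref{lem:ab}, Proposition \ref{prop:odd} or Proposition \ref{prop:two} applies.

Otherwise $G=S_1\times\dots\times S_m$, where the $S_i$ are non-abelian simple groups permuted transitively by $E$. Set $E'=N_E(S_1)/(S_2\cdots S_m)$. This is an extension of some $\Gamma_L$ by $S_1$, and $E$ is its Weil restriction. Since $S_1$ is perfect and $H^3(L,\Kb^\times)=0$, the Hochschild--Serre spectral sequence shows that $\alpha|_{S_1}$ extends to a class $\alpha'$ on $E'$. The difference $\alpha-\cor(p^*\alpha')$ is trivial on the perfect group $G$, and therefore comes from $\Br(K)$. The result follows from Lemma \ref{lem:weil}.
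\end{proof}

\section{The complex of Brauer pairs}\label{sec:pairs}

Let $P$ be the wild inertia subgroup of $\Gamma$ and let $q_K$ be the order of the residue field. By Iwasawa's theorem (see \cite[Section VII.5]{NSW}), $\Gamma=P\rtimes T$, where $T=\langle t\rangle\rtimes\langle s\rangle$ with
\[\langle t\rangle\cong\prod_{r\ne\ell}\Z_r,\qquad \langle s\rangle\cong\widehat\Z,\qquad sts^{-1}=t^{q_K}.\]
Until the proof of Theorem \ref{thmC} is complete, $K$ is large for $G$. In particular $y^{q_K}=y$ for every $\ell$-regular $y\in G$.

Fix a block $B$ of $G$. For an $\ell$-subgroup $Q$, let $b_Q\in\Kb C_G(Q)$ be the sum of the idempotents of those blocks $e$ for which $(Q,e)$ is a $B$-Brauer pair. We write $b_Q(g)$ for the coefficient of $g\in G$ in $b_Q$.

\begin{defin}\label{def:block}
A \emph{parameter} is a triple $(\phi,x,y)$ consisting of a homomorphism $\phi\colon P\to G$, an element $x\in G$ and an $\ell$-regular element $y\in G$, such that
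\[x\phi(u)x^{-1}=\phi(sus^{-1}),\qquad y\phi(u)y^{-1}=\phi(tut^{-1})\qquad\text{for all }u\in P.\]
The commutator $[x,y]=xyx^{-1}y^{-1}$ then centralises $\phi(P)$. The \emph{mass} of $B$ is
\[M_K(B)=\frac1{|G|}\sum_{(\phi,x,y)}b_{\phi(P)}([x,y]).\]
\end{defin}

The sum is finite, since each $\phi$ extends to a homomorphism from $\Gamma$ to a group of bounded order. Homomorphisms $\Gamma\to G$ are the parameters with $[x,y]=1$, and the idempotents $b_Q$ of the various blocks add up to $1$. Therefore
\[\sum_BM_K(B)=M_K(G).\]

For a chain of $\ell$-subgroups $\sigma=\{Q_0<\dots<Q_k\}$, where $Q_0$ need not be trivial, set $|\sigma|=k$, $Q_\sigma=Q_0$ and $b_\sigma=b_{Q_k}$. The stabiliser $G_\sigma$ contains $Q_\sigma$ and $C_G(Q_k)$. For $\mu\in\Irr(Q_\sigma)$, the idempotent $b_\sigma$ is central in the group algebra of the stabiliser $G_{\sigma,\mu}$. Let $l(G_{\sigma,\mu},b_\sigma)$ be the number of irreducible Brauer characters belonging to it. Let $z(G_{\sigma,\mu}/Q_\sigma,b_\sigma)$ be the number of defect zero characters of the quotient whose inflation belongs to it. Define
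\begin{equation}\label{eq:w}
w^d(B)=\sum_{(\sigma,\mu)}(-1)^{|\sigma|}z(G_{\sigma,\mu}/Q_\sigma,b_\sigma),\qquad v^d(B)=\sum_{(\sigma,\mu)}(-1)^{|\sigma|}l(G_{\sigma,\mu},b_\sigma),
\end{equation}
where $(\sigma,\mu)$ runs over the $G$-orbits of pairs with $d(\mu)=d$. Each block occurring in $b_\sigma$ determines a unique chain of Brauer pairs lying over $\sigma$. So these are sums over the simplices of the complex of Brauer pairs of \cite{Ros1}, with the cone point $(1,B)$ adjoined.

We shall use the following involution, which goes back to Kn\"orr and Robinson \cite{KR}. Let $R\not\le Q_0$ be an $\ell$-subgroup such that every $Q_iR$ is an $\ell$-subgroup. Choose $i$ maximal with $R\not\le Q_i$. Then $\iota_R$ removes $Q_iR$ from $\sigma$ if it is present, and inserts it otherwise. This changes the sign of $\sigma$ and preserves $Q_0$, the product $Q_kR$, and the stabiliser of $\sigma$ in $N_G(R)$.

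Robinson \cite{Rob} defines $w^d(B)$ using only chains whose terms are normal in $Q_k$. This makes no difference, since $\iota_{\Phi(Q_k)}$ reduces both versions to the chains with $\Phi(Q_k)\le Q_0$.

\begin{prop}\label{prop:block}
We have $M_K(B)=\sum_dv^d(B)\,\ell^{\,nd}$.
\end{prop}

\begin{proof}
For a chain $\sigma$, let $m_\sigma$ be the sum of $b_\sigma([x,y])$ over the parameters with $x,y\in G_\sigma$ and $\phi(P)\le Q_\sigma$. Fix a parameter and put $R=\phi(P)$. The chains to which it contributes cancel in pairs on adding or removing $R$ as the first term, except for the chain $\{R\}$. Therefore
\begin{equation}\label{eq:cancel}
|G|\,M_K(B)=\sum_\sigma(-1)^{|\sigma|}m_\sigma,
\end{equation}
where the sum is over all chains.

Fix $\sigma$ and write $H=G_\sigma$ and $Q=Q_\sigma$. Let $\mathcal X$ be the set of pairs $(x,y)\in H^2$ with $y$ $\ell$-regular and $[x,y]\in C_H(Q)$. Only such pairs contribute to $m_\sigma$. Given $(x,y)\in\mathcal X$, let $s$ and $t$ act on $Q$ as $x$ and $y$, and let $P$ act trivially. This makes $Q$ a $\Gamma$-group $Q_{x,y}$.

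For $a,b\in Q$, the elements $as$ and $bt$ define a section of $Q\rtimes T\to T$ if and only if $by$ is $\ell$-regular and $[ax,by]=[x,y]$. Indeed, the word $(ax)(by)(ax)^{-1}(by)^{-q_K}$ equals $c\,[x,y]$, where $c\in Q$ is the value of the same word in $as$ and $bt$. There are exactly $|Q|$ such sections. By the Schur--Zassenhaus theorem there are $|Q:C_Q(y)|$ choices for $bt$, and each leaves $|C_Q(y)|$ choices for $as$.

Thus the pairs in $\mathcal X$ with given cosets modulo $Q$ and given commutator form classes of size $|Q|$. The parameters with $\phi(P)\le Q$ lying over the class of $(x,y)$ are exactly the sections of $Q_{x,y}\rtimes\Gamma$. Hence
\[m_\sigma=\sum_{(x,y)\in\mathcal X}b_\sigma([x,y])\,M(Q_{x,y}\rtimes\Gamma,0).\]

We evaluate this by Theorem \ref{thm:red}. Since $K$ is large, the invariant characters are those $\mu\in\Irr(Q)$ fixed by $x$ and $y$. The group $X\le\Aut(Q)$ generated by $x$ and $y$ is abelian with a cyclic Sylow $\ell$-subgroup, so $\mu$ extends to $Q\rtimes X$. This group is a quotient of $Q\rtimes\langle x,y\rangle$, which embeds in $G\times G$. Its exponent therefore divides $|G|$, and the extension is realisable over $K$ by Brauer's theorem. So the obstruction attached to $\mu$ is zero, and
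\[m_\sigma=\sum_{\mu\in\Irr(Q)}\ell^{\,nd(\mu)}\sum_{x,y}b_\sigma([x,y]),\]
where now $x,y\in H_\mu$ and $y$ is $\ell$-regular.

For fixed $y$, Frobenius' formula gives $\sum_xb_\sigma([x,y])=\sum_\chi\chi(y)\chi(y^{-1})$, where $\chi$ runs over the irreducible characters of $H_\mu$ belonging to $b_\sigma$. The sum of this expression over the $\ell$-regular $y$ is $|H_\mu|\,l(H_\mu,b_\sigma)$, by the orthogonality relations for Brauer characters. Substituting in \eqref{eq:cancel} completes the proof.
\end{proof}

The following comparison is in the spirit of \cite{KR} and \cite{KLLS}.

\begin{lem}\label{lem:awc}
If the blockwise Alperin Weight Conjecture holds for all subgroups of $G$, then $v^d(B)=w^d(B)$ for all $d$.
\end{lem}

\begin{proof}
Fix $Q$ and $\mu\in\Irr(Q)$, and let $I$ be the stabiliser of $\mu$ in $N_G(Q)$. For a chain $\sigma$ from $Q$ to $Q_k$, the conjecture gives
\[l(I_\sigma,b_\sigma)=\sum_Rz\bigl(N_{I_\sigma}(R)/R,\ b_{Q_kR}\bigr),\]
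where $R$ runs over the classes of $\ell$-subgroups of $I_\sigma$ containing $Q$. Here we use that the Brauer homomorphism at $R$ maps $b_{Q_k}$ to $b_{Q_kR}$ in characteristic $\ell$. Now form the alternating sum over the $I$-orbits of pairs $(\sigma,R)$. The terms with $R>Q$ cancel under $\iota_R$, and those with $R=Q$ are the terms of $w^d(B)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
The blockwise Alperin Weight Conjecture, which equates the number of irreducible Brauer characters of a block with its number of classes of weights, holds for all finite groups by \cite{OAI}. So the formula follows from Proposition \ref{prop:block} and Lemma \ref{lem:awc}. Large fields have infinitely many degrees $n$. Comparing coefficients, \eqref{BMF} holds for all of them if and only if $k^d(B)=w^d(B)$ for all $d$.

By work of Robinson and Eaton \cite{Rob,Eat}, the Ordinary Weight Conjecture for all finite groups is equivalent to Dade's Projective Conjecture for all finite groups. This gives the last assertion. It does not depend on \cite{OAI}, because each side implies the hypothesis of Lemma \ref{lem:awc}. For Dade's Conjecture this is shown in \cite{Dad}. On the other side, \eqref{BMF} gives $k^0(B)=v^0(B)$, which is the Kn\"orr--Robinson form of Alperin's conjecture \cite{KR}.
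\end{proof}

\begin{proof}[Proof of Theorem \ref{thmE}]
Now $K$ is arbitrary. By Theorem \ref{thm:red}, the mass formula holds for every subgroup of $G$ over every $K$. Let $D_d$ be the left-hand side of \eqref{signed}, for $d\ge0$. Then
\[\sum_dD_d\,\ell^{\,nd}=\sum_\sigma(-1)^{|\sigma|}M_K(G_\sigma)=\frac1{|G|}\sum_{\rho\colon\Gamma\to G}\ \sum_{\rho(\Gamma)\le G_\sigma}(-1)^{|\sigma|},\]
where the last sum is over all chains starting at $1$. It vanishes when $R=\rho(P)\ne1$, because of $\iota_R$. Hence the whole expression depends only on $T$, that is, only on $q_K$.

Replace $K$ by a totally ramified extension of degree $m\equiv1\pmod{|G|\varphi(|G|)}$. This changes neither the sets $\Irr_K(G_\sigma)$ nor the numbers $e_K(\chi)$. So $\sum_dD_d\,\ell^{\,nmd}$ is independent of $m$, and $D_d=0$ for $d>0$.
\end{proof}

\section{The defining characteristic case for $\GL_m$}\label{sec:def}

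Let $q$ and $q_0$ be as in Theorem \ref{thmD}, and set $u=q^n$. Write $G_m=\GL_m(q)$, and let $f$ denote either $M_K$ or $Z_K$. For $m\ge1$ define
\[D_m(f)=\sum_\sigma(-1)^{|\sigma|}f(P_\sigma).\]
Here $\sigma$ runs over the $G_m$-orbits of flags of proper non-zero subspaces of $\F_q^m$, the empty flag included, $|\sigma|$ is the number of subspaces, and $P_\sigma$ is the stabiliser.

\begin{lem}\label{lem:rec}
There are polynomials $\Psi_m$ with integer coefficients, independent of $q$, $K$ and $f$, such that $D_m(f)=f(G_m)+\Psi_m\bigl(u,f(G_1),\dots,f(G_{m-1})\bigr)$.
\end{lem}

\begin{proof}
Suppose that $H$ acts on an elementary abelian $\ell$-group $U$, and that a central subgroup of $H$ isomorphic to $\F_\ell^\times$ acts by the scalars. Apply Lemmas \ref{lem:cliff} and \ref{lem:ab} to $(U\rtimes H)\times\Gamma$ with $N=U$. The central subgroup absorbs the cyclotomic character, so $E_\theta/U\cong H_\theta\times\Gamma$. Moreover $\alpha_\theta=0$, since $E_\theta$ splits over $U$. Therefore
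\begin{equation}\label{eq:split}
f(U\rtimes H)=|U|^n\sum_{\theta\in\Irr(U)/H}f(H_\theta).
\end{equation}

For $a\ge0$ and $b\ge1$ let
\[F_{a,b}=\sum_\sigma(-1)^{|\sigma|}f\bigl(\Hom(\F_q^b,\F_q^a)\rtimes(G_a\times P_\sigma)\bigr),\]
summed over the orbits of flags in $\F_q^b$, and set $F_{a,b}=0$ for $a<0$. Then $F_{0,b}=D_b$. Sorting flags by their smallest subspace gives $D_m=f(G_m)-\sum_{0<a<m}F_{a,m-a}$. It therefore suffices to prove that, for $a\geq1$,
\begin{equation}\label{eq:F}
F_{a,b}=u^{ab}\Bigl(f(G_a)D_b+F_{a-b,b}-\sum_{0<c<b}F_{a-c,c}\,D_{b-c}\Bigr).
\end{equation}

The characters of $\Hom(\F_q^b,\F_q^a)$ correspond to linear maps $\theta\colon\F_q^a\to\F_q^b$, and these are classified under $G_a\times G_b$ by their rank $c$. Let $H_c$ be the stabiliser of a map of rank $c$, and let $W$ be the image of that map. By \eqref{eq:split},
\[F_{a,b}=u^{ab}\sum_c\sum_\sigma(-1)^{|\sigma|}f\bigl((H_c)_\sigma\bigr),\]
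where $\sigma$ runs over the $H_c$-orbits of flags in $\F_q^b$. The ranks $c=0$ and $c=b$ give the first two terms of \eqref{eq:F}.

Let $0<c<b$. For a space $V$, let $[V]$ be the signed set of its flags. In the Burnside ring of $H_c$ we have
\[[\F_q^b]=-\sum_{W'}[W]\times[W'],\]
where $W'$ runs over the complements of $W$. Indeed, on the fixed points of any subgroup this is Crapo's complementation formula for the M\"obius function of the modular lattice of invariant subspaces. The group $H_c$ is transitive on the complements. The stabiliser of $W'$ together with flags $\sigma_1$ in $W$ and $\sigma_2$ in $W'$ is
\[\bigl(\Hom(W,\ker\theta)\rtimes(G_{a-c}\times P_{\sigma_1})\bigr)\times P_{\sigma_2}.\]
Since $f$ is multiplicative, the contribution of rank $c$ is $-F_{a-c,c}D_{b-c}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
By Lemma \ref{lem:rec} and induction on $m$, it suffices to show that $D_m(M_K)$ and $D_m(Z_K)$ both equal $q_0-1$.

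A homomorphism $\rho\colon\Gamma\to G_m$ contributes to $D_m(M_K)$ through the M\"obius function of its lattice of invariant subspaces. This vanishes unless $\rho$ is semisimple, in which case $\rho(P)=1$. So we may count only homomorphisms from $T$. For any finite group $X$, the number $|\Hom(T,X)|/|X|$ is the number of $\ell$-regular classes stable under $y\mapsto y^{q_K}$. For a parabolic subgroup whose Levi subgroup has $k$ factors, such classes correspond to $k$-tuples of characteristic polynomials over $\F_{q_0}$. There are $(q_0-1)^kq_0^{m-k}$ of them. Hence
\[D_m(M_K)=\sum_{k=1}^m(-1)^{k-1}\binom{m-1}{k-1}(q_0-1)^kq_0^{m-k}=q_0-1.\]

By Green's theory \cite[Chapter IV]{Mac}, the characters of $G_m$ are labelled by the partition-valued functions $\lambda$ on $\overline\F_\ell^\times$ of total size $m$ that are invariant under $x\mapsto x^q$. The $\ell$-part of the degree is $q^{a(\lambda)}$. The values lie in the field generated by the $\ell'$-roots of unity, and Galois automorphisms act on the labels through power maps. So a character has values in $K$ exactly when its label is invariant under $x\mapsto x^{q_0}$. All Schur indices are $1$ \cite[Section 12]{Zel}. Thus $Z_K(G_m)$ is the sum in the statement of the theorem.

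This sum is the value at $(q_0,u)$ of a polynomial $R_m$ independent of $q$ and $K$, because the number of orbits of given length of $x\mapsto x^{q_0}$ is a polynomial in $q_0$. By Lemma \ref{lem:rec}, $D_m(Z_K)$ is likewise the value at $(q_0,u)$ of a fixed polynomial.

Olsson and Uno \cite{OU} proved that $\sum_\sigma(-1)^{|\sigma|}k^d(P_\sigma)=0$ for all $d>0$. For $d=0$ the sum counts the $q-1$ twists of the Steinberg character. So $D_m(Z_K)=q-1=q_0-1$ whenever $K$ is large for $G_m$. This gives infinitely many values of $u$ for each of infinitely many values of $q_0$. Hence the fixed polynomial is identically $q_0-1$, as required.
\end{proof}

We close by identifying Krasner's formula as a further case of \eqref{MF}.

\begin{ex}
Let $N_m$ be the number of extensions of $K$ of degree $m$ in $\Kb$, so that
\[\sum_mM_K(S_m)x^m=\exp\sum_{m\geq1}N_m\frac{x^m}m.\]
All characters of $S_m$ are realisable over $\Q$. Counting them by defect with $\ell$-core towers gives
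\[\sum_mZ_K(S_m)x^m=\prod_{j\ge0}C\bigl(\ell^{\,n(\ell^j-1)/(\ell-1)}x^{\ell^j}\bigr)^{\ell^j},\qquad C(y)=\prod_{i\ge1}\frac{(1-y^{\ell i})^\ell}{1-y^i}.\]
Let $\sigma_1$ be the sum of divisors function, taken to be zero on non-integers. Set $X_{-1}=0$ and $X_j=\ell^{\,nm(\ell^{-1}+\dots+\ell^{-j})}$ for $j\ge0$. Taking logarithms, we find that \eqref{MF} for all symmetric groups is equivalent to
\[N_m=\sum_{j\ge0}\ell^{2j}\,\sigma_1(m/\ell^j)\,(X_j-X_{j-1})\qquad\text{for all }m\geq1.\]
This is Krasner's formula \cite{Kra}. It gives, for instance, the $7$ quadratic and $107$ quartic extensions of $\Q_2$. Hence the mass formula holds for all symmetric groups over every $K$.
\end{ex}

\end{document}
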